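# The sharp threshold for the zero diffusion–dispersion limit of the Korteweg–de Vries–Burgers equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nonzero datum in $L^2(\mathbb R)$, we prove that the solutions of $u_t+uu_x+\delta u_{xxx}=\varepsilon u_{xx}$ converge to the entropy solution of Burgers' equation as $\varepsilon,\delta\to0$ if and only if $\delta/\varepsilon\to0$. Convergence for the Cauchy problem was previously known for $\delta=O(\varepsilon^2)$. For bounded data and $\varepsilon^2\log(1/\varepsilon)\le|\delta|\le\varepsilon$, the $L^2$ error near a shock has exact order $(|\delta|/\varepsilon)^{1/2}$. The main tool is a comparison principle for this third-order equation, in which the minimum of a function is replaced by the ground state energy of a Schrödinger operator. We also prove convergence beyond $\delta=O(\varepsilon^2)$ for all smooth uniformly convex fluxes with bounded second derivative.

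## 1. Introduction

Which balance between diffusion and dispersion makes the solutions of

$$u_t+f(u)_x+\delta u_{xxx}=\varepsilon u_{xx},\qquad \varepsilon>0,\quad \delta\neq0, \tag{1.1}$$

converge to the entropy solution of $u_t+f(u)_x=0$? The model case is the KdV–Burgers equation

$$u_t+uu_x+\delta u_{xxx}=\varepsilon u_{xx},\qquad x\in\mathbb R,\ t>0. \tag{1.2}$$

The entropy solution is the limit when $\delta=0$. When $\varepsilon=0$, oscillations persist and the weak limit is different [LL].

### Previous results

Schonbek [S] proved subsequential strong convergence to a weak solution for suitably prepared data. She assumed $\delta=O(\varepsilon^2)$ for (1.2), and $\delta=O(\varepsilon^3)$ for general fluxes of quadratic growth. For Burgers' flux, the quadratic entropy inequality identifies an $L^4$ limit as the entropy solution [DOW].

LeFloch and Natalini [LN] treated nonlinear diffusion, and Correia and LeFloch [CL] treated several space dimensions. For linear diffusion and Lipschitz flux, convergence to the entropy solution holds when $\delta=o(\varepsilon^2)$ [CL, KL]. Compactness results for $\delta=O(\varepsilon^2)$ are in [KL, HT]. The recent limits near a single shock in [CEKS] also have $\delta/\varepsilon^2$ bounded.

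For nonconvex fluxes, nonclassical shocks appear when $\delta\sim\varepsilon^2$ [JMS]. This scale has been described as optimal for (1.2) as well [KL, §1]. However, Perthame and Ryzhik [PR] showed that, for convex fluxes, *travelling waves* converge to the entropy shock in the much larger range $\delta=o(\varepsilon)$. To my knowledge, the Cauchy problem in the range $\varepsilon^2\ll|\delta|\lesssim\varepsilon$ has remained open. There a shock profile contains an unbounded number of oscillations of order-one amplitude, and the entropy production estimates of the works above are no longer uniform.

### Results

For $u_0\in L^2(\mathbb R)$, the entropy solution $U$ of Burgers' equation is given by the Hopf–Lax formula:

$$h_0(x)=\int_0^xu_0,\qquad H(t,x)=\min_y\Big[h_0(y)+\frac{(x-y)^2}{2t}\Big],\qquad U=H_x. \tag{1.3}$$

We say that $U$ *has a shock* in an open set if $(U^2/2)_t+(U^3/3)_x$ does not vanish identically there.

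**Theorem 1 (sharp threshold).** *Let $0\ne u_0\in L^2(\mathbb R)$ and $\varepsilon_n,\delta_n\to0$. Let $u_n$ solve (1.2) with these parameters and with data converging weakly in $L^2$ to $u_0$. The following are equivalent:*

- (a) $\delta_n/\varepsilon_n\to0$;
- (b) $u_n\to U$ *in* $L^2_{\rm loc}([0,\infty)\times\mathbb R)$;
- (c) $u_n\to U$ *in distributions on* $(0,\infty)\times\mathbb R$.

**Theorem 2 (sharp rate).** *Let $u_0\in L^2(\mathbb R)$, and let $\Omega\Subset(0,\infty)\times\mathbb R$ be open.*

(i) *If $|u_0|\le M$ and $|\delta|\le\varepsilon\le1/2$, the solution of (1.2) with datum $u_0$ satisfies*

$$\|u-U\|_{L^2(\Omega)}^2\le C(M,\Omega)\Big(\frac{|\delta|}{\varepsilon}+\varepsilon\log\frac1\varepsilon\Big).$$

(ii) *Suppose that $U$ has a shock in $\Omega$, that $\varepsilon_n,\delta_n\to0$, and that $|\delta_n|/\varepsilon_n^2\to\infty$. Then any solutions $u_n$ of (1.2) with data bounded in $L^2$ satisfy*

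$$\liminf_{n\to\infty}\ \frac{\|u_n-U\|^2_{L^2(\Omega)}}{\min\{1,|\delta_n|/\varepsilon_n\}}>0 .$$

The two bounds match as $\varepsilon\to0$ throughout the range $\varepsilon^2\log(1/\varepsilon)\le|\delta|\le\varepsilon$.

**Theorem 3 (convex fluxes).** *Let $f$ be smooth with $0<c_0\le f''\le C_0$. Let $u_n\in C([0,T];L^2)\cap C^1((0,T];H^\infty)$ solve (1.1), with $\varepsilon_n\to0$ and $u_n(0)\rightharpoonup u_0$ in $L^2$. Assume that*

$$\text{either}\qquad\delta_n=o(\varepsilon_n^{3/2})\qquad\text{or}\qquad (1+\|u_n\|_{L^\infty})\,\delta_n=o(\varepsilon_n).$$

*Then $u_n$ converges in $L^2_{\rm loc}([0,T]\times\mathbb R)$ to the entropy solution with datum $u_0$.*

All these results are one-dimensional. For non-quadratic fluxes, the full range $\delta=o(\varepsilon)$ is obtained only under the amplitude hypothesis in Theorem 3.

### Method

As in [DOW], we work with a primitive $h$ of $u$. When $\delta=0$, the maximum principle says that $\min_x(h-\zeta)$ is nondecreasing for every subsolution $\zeta$. We show that for $\delta>0$ the same is true of the lowest eigenvalue of

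$$h-\zeta+\theta\,(-6\delta\partial_x^2-u),\qquad\text{provided }\ \theta\ge\frac{3\delta}{2\varepsilon}.$$

The operator in parentheses is the Lax operator of KdV [La]. The maximum principle therefore survives, at the price of a correction of size $\delta/\varepsilon$.

For necessity we use the diagonal Green's function of the Lax operator as an approximate entropy. It is a classical conserved density of KdV, and its use here is inspired by Killip and Vişan [KV].

## 2. Preliminaries

The symmetry $u(t,x)\mapsto-u(t,-x)$ changes the sign of $\delta$ and preserves entropy solutions of Burgers' equation. In Sections 2–5 we therefore assume $\delta>0$. We write $\|\cdot\|$ for the $L^2(\mathbb R)$ norm and $A$ for a bound on the $L^2$ norms of the data. We write $g_\sigma$ for the centred Gaussian density of variance $\sigma^2$. Convolutions are in $x$.

We use the following well-posedness result [MR]. For $s\ge0$, equation (1.2) has a global flow, continuous from $H^s$ to $C([0,T];H^s)$ for each $T$, and its solutions belong to $C((0,\infty);H^\infty)$. In particular,

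$$\|u(t)\|^2+2\varepsilon\int_0^t\|u_x\|^2=\|u(0)\|^2\le A^2. \tag{2.1}$$

Let $h$ be the primitive of $u$ with $h(0)=h_0$ that solves

$$\mathcal R[h]:=h_t+\tfrac12h_x^2+\delta h_{xxx}-\varepsilon h_{xx}=0 .$$

Its additive constant at time $t$ is determined by

$$g_\sigma*h(t)=g_\sigma*h_0-\int_0^t\big(\tfrac12g_\sigma*u^2+\delta g_\sigma''*u-\varepsilon g_\sigma'*u\big).$$

Thus $h$ depends continuously on $u_0\in L^2$, locally uniformly in $(t,x)$. This formula and Cauchy–Schwarz give

$$\begin{aligned}|h(t,x)-h(t,x')|&\le A|x-x'|^{1/2},\\ \|h(t)-h(t')\|_\infty&\le C_A\big[\sigma^{1/2}+|t-t'|(\sigma^{-1}+\varepsilon\sigma^{-3/2}+|\delta|\sigma^{-5/2})\big]\end{aligned} \tag{2.2}$$

for every $\sigma>0$.

Minimizers in (1.3) satisfy $|x-y|\le(2At)^{2/3}$. Hence weak $L^2$ convergence of the data implies locally uniform convergence of $H$. We also use the following standard properties of the Hopf–Lax solution (see [D]). For $t>0$, $H$ is locally Lipschitz, $H_t+U^2/2=0$ a.e., and

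$$\begin{gathered}\|U(t)\|\le A,\qquad |U|\le(2A)^{2/3}t^{-1/3},\qquad U_x\le1/t,\\ |H(t,x)-H(t',x')|\le C_A\big(|x-x'|^{1/2}+|t-t'|^{1/3}\big).\end{gathered} \tag{2.3}$$

In particular, $U\in BV_{\rm loc}$ for $t>0$. If $|u_0|\le M$, then $|H_x|\le M$ and $|H_t|\le M^2/2$.

## 3. A comparison principle

In this section $u_0\in C_c^\infty$. On $[0,T]\times\mathbb R$ consider a function

$$\zeta(t,x)=-\alpha(t)(x-y)^2+\zeta_1(t,x),$$

where $\alpha>0$ is smooth and $\zeta_1$ is bounded together with all its derivatives. For $\theta>0$ define

$$\mathcal L(t)=-6\delta\theta\,\partial_x^2+h-\theta u-\zeta .$$

This is a harmonic oscillator with a smooth bounded perturbation. Its lowest eigenvalue $\lambda(t)$ is simple and $C^1$ in $t$. Its normalized ground state $\psi(t,\cdot)$ is a positive Schwartz function.

**Proposition 4.** *Put $v=u-\zeta_x$ and $p=(\log\psi)_{xx}$. Then*

$$\dot\lambda=\int\Big[\tfrac12(v+6\delta p)^2+6\delta(2\varepsilon\theta-3\delta)p^2-\mathcal R[\zeta]\Big]\psi^2\,dx. \tag{3.1}$$

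*Consequently, if $\mathcal R[\zeta]\le0$ and $\theta\ge3\delta/(2\varepsilon)$, then $\lambda$ is nondecreasing. If $\mathcal R[\zeta]\le0$ and $\theta\ge3\delta/\varepsilon$, then*

$$\dot\lambda\ge\frac14\int v^2\psi^2\,dx. \tag{3.2}$$

*Proof.* Write $\rho=\psi^2$, $\langle F\rangle=\int F\rho\,dx$, and $W=h-\theta u-\zeta-\lambda$. The eigenvalue equation is $6\delta\theta\psi_{xx}=W\psi$. It implies

$$3\delta\theta\rho_{xxx}=2W\rho_x+W_x\rho .$$

Multiply by $\phi=3\theta u+2W$ and integrate by parts:

$$3\delta\theta\langle\phi_{xxx}\rangle=\langle2\phi_xW+\phi W_x\rangle .$$

Since $W_x=v-\theta u_x$ and $\phi_x=\theta u_x+2v$, the right side is $\langle6vW+3\theta uv-3\theta^2uu_x\rangle$. Dividing by $3\theta$ gives

$$\theta\langle uu_x+\delta u_{xxx}\rangle=\langle uv+2vW/\theta-2\delta v_{xx}\rangle. \tag{3.3}$$

First-order perturbation theory gives $\dot\lambda=\langle(h-\zeta)_t-\theta u_t\rangle$, and

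$$(h-\zeta)_t=\tfrac12v^2-uv-\delta v_{xx}+\varepsilon v_x-\mathcal R[\zeta].$$

Using (1.2) and (3.3), we obtain

$$\dot\lambda=\big\langle\tfrac12v^2+2vW/\theta-3\delta v_{xx}+\varepsilon W_{xx}-\mathcal R[\zeta]\big\rangle. \tag{3.4}$$

Let $\omega=\psi_x/\psi$, so that $p=\omega_x$ and $\omega_x+\omega^2=W/(6\delta\theta)$. A solution of this Riccati equation on all of $\mathbb R$ satisfies

$$|\omega(x)|\le1+\sup_{|x'-x|\le1}|W(x')/(6\delta\theta)|^{1/2},$$

because otherwise it blows up within distance one of $x$. So $\omega$ and its derivatives grow at most polynomially, and the integrations by parts below have no boundary terms.

The eigenvalue equation gives

$$2W\rho/\theta-3\delta\rho_{xx}=6\delta(\psi\psi_{xx}-\psi_x^2)=6\delta p\rho .$$

Hence $\langle2vW/\theta-3\delta v_{xx}\rangle=6\delta\langle vp\rangle$. Next, $W_x\rho=6\delta\theta(p_x+2\omega p)\rho=6\delta\theta(p\rho)_x$, so

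$$\langle W_{xx}\rangle=-2\int\omega W_x\rho\,dx=12\delta\theta\langle p^2\rangle .$$

Therefore (3.4) reads

$$\dot\lambda=\big\langle\tfrac12v^2+6\delta vp+12\varepsilon\delta\theta p^2-\mathcal R[\zeta]\big\rangle,$$

which is (3.1). If $\varepsilon\theta\ge3\delta$, the quadratic expression in $(v,p)$ is at least $\frac14v^2+(\frac12v+6\delta p)^2$. This proves (3.2). ∎

## 4. Convergence and the upper bound

Set

$$\nu=\varepsilon+3\delta/\varepsilon,\qquad E(T)=\nu+\varepsilon\log(1+T/\nu).$$

Then $\varepsilon\le\nu$ and $\delta\le\nu^2/12$.

**Proposition 5.** *Let $h$ and $H$ have the same datum, with $\|u_0\|\le A$, and let $T>0$.*

- (i) *If $|u_0|\le M$, then* $\|g_\nu*(h-H)(T)\|_\infty\le C_ME(T)$.
- (ii) *If $\nu\le1$, then* $\|(h-H)(T)\|_\infty\le C_A(\nu^{1/3}+E(T))$.

*Proof.* By continuous dependence we may assume $u_0\in C_c^\infty$. Fix $y\in\mathbb R$.

**Step 1: upper bounds.** Fix $y_0\in\mathbb R$. For $0\le t\le T$ put

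$$c=\frac{y-y_0}{T},\qquad r=\min(t,T-t),\qquad\sigma(t)^2=\varepsilon r+\nu^{4/3}(\nu+r)^{2/3}.$$

Let $\rho=g_{\sigma(t)}(x-y_0-ct)$ and $\xi=(x-y_0-ct)/\sigma$. Then $\rho_t+((c+\dot\sigma\xi)\rho)_x=0$, and so

$$\frac d{dt}\int h\rho=\int\big(\beta u-\tfrac12u^2\big)\rho,\qquad \beta=c+\Big(\dot\sigma+\frac\varepsilon\sigma\Big)\xi-\frac{\delta}{\sigma^2}(\xi^2-1).$$

The right side is at most

$$\frac12\int\beta^2\rho=\frac{c^2}2+\frac12\Big(\dot\sigma+\frac\varepsilon\sigma\Big)^2+\frac{\delta^2}{\sigma^4}\le\frac{c^2}2+\frac{C\varepsilon}{\nu+r}+\frac{C\nu^{4/3}}{(\nu+r)^{4/3}} .$$

Here we used $\sigma^2\ge\varepsilon(\nu+r)$ and $\sigma^2\ge\nu^{4/3}(\nu+r)^{2/3}$. Since $\sigma(0)=\sigma(T)=\nu$, integration in time gives

$$(g_\nu*h)(T,y)\le(g_\nu*h_0)(y_0)+\frac{(y-y_0)^2}{2T}+CE(T).$$

Take for $y_0$ a minimizer in (1.3). In case (i), convolution with $g_\nu$ changes $h_0$ and $H$ by at most $M\nu$. In case (ii), it changes $h_0$ and $h$ by at most $A\nu^{1/2}$. Both upper bounds follow.

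**Step 2: the comparison function.** Apply Proposition 4 with $\theta=\nu$ and

$$\zeta=-\frac{(x-y)^2}{2s}-\varepsilon\log\frac{T+\nu}{s},\qquad s=T+\nu-t .$$

Direct calculation gives $\mathcal R[\zeta]=0$, so (3.2) holds.

Let $k(x)=\nu^{-1}e^{-x/\nu}\mathbf 1_{x>0}$ and $\rho_*=(k*g_\nu)(\cdot-y)$. This probability density satisfies

$$\rho_*+\nu\rho_*'=g_\nu(\cdot-y),\qquad\int(x-y)^2\rho_*=3\nu^2,\qquad\int\frac{(\rho_*')^2}{\rho_*}\le\int\frac{(g_\nu')^2}{g_\nu}=\nu^{-2}.$$

The inequality is Cauchy–Schwarz in the convolution. The first identity shows that $\int(h-\nu u)\rho_*=(g_\nu*h)(y)$. Testing $\mathcal L(T)$ on $\sqrt{\rho_*}$ therefore gives

$$\lambda(T)\le(g_\nu*h)(T,y)+2E(T). \tag{4.1}$$

**Step 3: lower bound in (i).** Dropping the kinetic term in $\mathcal L(0)$ gives $\lambda(0)\ge H(T+\nu,y)-M\nu$. The conclusion follows from $\lambda(T)\ge\lambda(0)$, (4.1), and the Lipschitz bounds on $H$.

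**Step 4: lower bound in (ii).** Taking $\sigma=\nu^{2/3}$ in (2.2) gives $\|h(t)-h_0\|_\infty\le C_A\nu^{1/3}$ for $t\le\nu$. Together with (2.3), this settles the case $T\le\nu$.

Let $T>\nu$. Since $\nu\le s\le T+\nu$,

$$-\zeta-\nu\zeta_x\ge\frac{(x-y+\nu)^2}{2(T+\nu)}-\frac\nu2 .$$

Hence, for $t\le\nu$,

$$h-\zeta-\nu\zeta_x\ge b:=H(T+\nu,y-\nu)-C_A\nu^{1/3}.$$

The potential of $\mathcal L(t)$ is thus at least $b-\nu v$, so $\lambda\ge b-\nu\int v\psi^2$. By (3.2) and Cauchy–Schwarz,

$$\dot\lambda\ge\frac{(b-\lambda)_+^2}{4\nu^2}\qquad(0\le t\le\nu).$$

Whatever the value of $\lambda(0)$, this implies $(b-\lambda(t))_+\le4\nu^2/t$. Consequently $\lambda(T)\ge\lambda(\nu)\ge b-4\nu$. Now use (4.1) and (2.3). ∎

### Proof of (a) ⇒ (b) in Theorem 1

Here $\nu_n\to0$, and $\varepsilon_n\log(1+T/\nu_n)\to0$ because $\nu_n\ge\varepsilon_n$. By Proposition 5(ii) and the continuity of (1.3) under weak convergence of the data, $h_n\to H$ locally uniformly. Thus $u_n\rightharpoonup U$ in $L^2((0,T)\times\mathbb R)$ for each $T$. In distributions on $t>0$,

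$$\tfrac12u_n^2=-\partial_th_n-\delta_n\partial_x^3h_n+\varepsilon_n\partial_x^2h_n\longrightarrow-H_t=\tfrac12U^2 .$$

Hence $\iint\chi(u_n-U)^2\to0$ for every $\chi\in C_c^\infty((0,\infty)\times\mathbb R)$. The strip $0<t<\tau$ contributes at most $4A^2\tau$ to the squared error, so (b) follows. ∎

### Proof of Theorem 2(i)

Now $\nu\le4$. Choose $T$ and $0\le\chi\in C_c^\infty((0,T)\times\mathbb R)$ with $\chi(t,x+l)\ge1$ whenever $(t,x)\in\Omega$ and $|l|\le4$. Then $\chi_\nu:=g_\nu*\chi\ge1/2$ on $\Omega$. Put $E=E(T)$ and $z=g_\nu*(h-H)$. By Proposition 5(i), $|z|\le CE$ for $t\le T$. Write

$$X:=\iint\chi_\nu(u-U)^2=\iint\chi_\nu(u^2-U^2)-2\iint\chi_\nu U(u-U).$$

The equations for $h$ and $H$, and the bound $|H_x|\le M$, give

$$\frac12\iint\chi_\nu(u^2-U^2)=\iint z\chi_t+\iint(z+g_\nu*H)(\varepsilon\chi_{xx}+\delta\chi_{xxx})=O(E).$$

For the other term, suppressing $t$ in the notation,

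$$\begin{aligned}\iint\chi_\nu U(u-U)={}&-\iint z\,\partial_x(\chi U)\\&+\iiint g_\nu(x-x')\chi(x')\,[U(x)-U(x')]\,(u-U)(x)\,dx\,dx'\,dt .\end{aligned}$$

The bounds $|U|\le M$ and $U_x\le1/t$ control the local variation of $U$. So the first integral on the right is $O(E)$, and

$$\iint\chi(x')\,|U(x'+l)-U(x')|^2\,dx'\,dt\le C|l|\qquad\text{for all }l.$$

By Cauchy–Schwarz, the triple integral is at most $C\sqrt{\nu X}$ in absolute value. Thus $X\le CE+C\sqrt{\nu X}$, whence $X\le CE$. Finally, $E\le C(\delta/\varepsilon+\varepsilon\log(1/\varepsilon))$. ∎

## 5. The lower bound and necessity

### An approximate entropy

Let $a=\sqrt{6\delta}$ and $K=i\kappa$ with $\kappa\ge1$. For $t>0$, let $G(x,y)$ be $a$ times the kernel of the resolvent

$$R=(-a^2\partial_x^2+K-u)^{-1}.$$

The resolvent exists and has norm at most $1/\kappa$ by self-adjointness. We have

$$G(x,y)=\psi_-(\min(x,y))\,\psi_+(\max(x,y)),$$

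where $\psi_\pm$ solve $a^2\psi''=(K-u)\psi$, decay exponentially at $\pm\infty$, and satisfy $a(\psi_-'\psi_+-\psi_-\psi_+')=1$. Put $\gamma(x)=G(x,x)$. If $u$ is replaced by a real constant $c$, then $\gamma$ equals

$$\eta(c)=\frac1{2\sqrt{K-c}},\qquad\operatorname{Re}\sqrt{K-c}>0 .$$

The function $q(c)=(2K-c)\eta(c)$ satisfies $q'=c\eta'$. So $(\eta,q)$ is a complex entropy pair for Burgers' equation.

**Lemma 6.** *For a solution of (1.2) and $t>0$,*

$$\gamma_t+\big((2K-u)\gamma-2\delta\gamma_{xx}\big)_x=\frac\varepsilon a\int G(x,y)^2u_{yy}(y)\,dy. \tag{5.1}$$

*Proof.* Since $R_t=Ru_tR$, we have $\gamma_t=a^{-1}\int G(x,y)^2u_t(y)\,dy$. Any product $\varrho$ of two solutions of $a^2\psi''=(K-u)\psi$ satisfies

$$a^2\varrho'''-4(K-u)\varrho'+2u'\varrho=0. \tag{5.2}$$

This applies to $\varrho(y)=G(x,y)^2$ for $y\neq x$. At $y=x$ this function is continuous, while $\varrho'$ jumps by $-2\gamma/a$ and $\varrho''$ jumps by $-2\gamma_x/a$. Multiply (5.2) by $u+2K$ and integrate by parts on both half-lines. The result is

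$$-\frac1a\int G(x,y)^2(uu_y+\delta u_{yyy})\,dy=\frac13\big(u_x\gamma-(u+2K)\gamma_x\big).$$

By (5.2) for $\varrho=\gamma$, the right side equals $-((2K-u)\gamma-2\delta\gamma_{xx})_x$. ∎

We next estimate Green's functions at scale $a=1$. Let $w\in L^2$ be real, smooth and bounded. Let $G_w$ be the kernel of $(-\partial^2+K-w)^{-1}$, and put

$$F(x)=G_w(x,0),\qquad\widetilde F(x)=\partial_yG_w(x,0).$$

For a constant potential $c\in[-B,B]$, with $k=\sqrt{K-c}$, the corresponding functions are

$$F_c=\frac{e^{-k|x|}}{2k},\qquad\widetilde F_c=\frac12\operatorname{sgn}(x)e^{-k|x|}.$$

Let $\mu=\min_{|c|\le B}\operatorname{Re}\sqrt{K-c}>0$, and define

$$D^2=\int|w-c|^2e^{-2\mu|x|}\,dx,\qquad m=\sup_{0<r\le1}\frac1{2r}\int_{-r}^r|w-c|\,dx .$$

**Lemma 7.** *With a constant $C$ depending only on $\kappa$ and $B$:*

- (i) $|F(0)|+\|F\|^2\le C(1+m)^{1/2}$ *and* $\|\widetilde F\|\le C(1+m)^{3/4}$.
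- (ii) $|F(0)-\eta(c)|+\|F\widetilde F-F_c\widetilde F_c\|_{L^1}\le C(D+m)$.
- (iii) *If* $0<\beta\le C^{-1}(1+\|w\|)^{-2/3}$, *then* $\|e^{\beta|x|}F\|^2\le C|F(0)|$.

*Proof.* (i) Both $\phi=F$ and $\phi=\widetilde F$ solve $\phi''=(K-w)\phi$ away from $0$. Their jumps at $0$ are

$$[F]=0,\qquad[F']=-1,\qquad[\widetilde F]=1,\qquad[\widetilde F']=0.$$

Multiplying by $\bar\phi$ and taking imaginary parts gives $\kappa\|\phi\|^2=-\operatorname{Im}[\phi'\bar\phi]$. Hence

$$\kappa\|F\|^2\le|F(0)|,\qquad\kappa\|\widetilde F\|^2\le|\widetilde F'(0+)|. \tag{5.3}$$

Let $d=c_1(1+m)^{-1/2}$. The number $\tau=d\int_0^d|K-w|$ is at most $2c_1^2(\kappa+B+1)$, so it is as small as we wish for a small $c_1=c_1(\kappa,B)\le1$. Put $l(x)=\phi(0+)+x\phi'(0+)$. Taylor's formula gives $\sup_{(0,d)}|\phi-l|\le\tau\sup_{(0,d)}|\phi|$. For small $\tau$, the equivalence of norms on affine functions yields

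$$|\phi(0+)|+d\,|\phi'(0+)|\le Cd^{-1/2}\|\phi\| .$$

With (5.3), this gives $\|F\|\le Cd^{-1/2}$, $|F(0)|\le C/d$ and $\|\widetilde F\|\le Cd^{-3/2}$.

(ii) If $D>1$, the claim follows from (i). Suppose $D\le1$. We have

$$F-F_c=(-\partial^2+K-w)^{-1}\big((w-c)F_c\big).$$

The same identity holds with tildes, since the jumps cancel in the difference. Hence $\|F-F_c\|+\|\widetilde F-\widetilde F_c\|\le CD$, and all four functions are bounded in $L^2$. This gives the product estimate. Also $F(0)-\eta(c)=\int F(w-c)F_c=O(D)$.

(iii) Let $\varphi=\beta\min(|x|,N)$ and $\phi=e^\varphi F$. Test the equation for $F$ with $e^\varphi\bar\phi$. The real and imaginary parts give

$$\|\phi'\|^2\le|F(0)|+\beta^2\|\phi\|^2+\int|w||\phi|^2,\qquad\kappa\|\phi\|^2\le|F(0)|+2\beta\|\phi'\|\|\phi\| .$$

We have $\int|w||\phi|^2\le\|w\|\,\|\phi\|^{3/2}\|\phi'\|^{1/2}$. For $\beta\le1$, Young's inequality therefore gives

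$$\|\phi'\|^2\le2|F(0)|+C(1+\|w\|)^{4/3}\|\phi\|^2,\qquad\kappa\|\phi\|^2\le2|F(0)|+\frac{4\beta^2}{\kappa}\|\phi'\|^2.$$

Under the stated condition on $\beta$, these imply $\|\phi\|^2\le C|F(0)|$. Let $N\to\infty$. ∎

### Proof of Theorem 2(ii)

Shrinking $\Omega$, we may assume it is a rectangle $I\times J$. Let $B=\sup_{I\times\mathbb R}|U|$, which is finite by (2.3).

As $\kappa\to\infty$, $\frac83K^{5/2}\eta''\to1$ uniformly on $[-B,B]$. Affine entropies have zero production. Therefore, in distributions on $\Omega$,

$$\tfrac83K^{5/2}\big(\eta(U)_t+q(U)_x\big)\longrightarrow(U^2/2)_t+(U^3/3)_x\neq0 .$$

So we can fix $\kappa$ and $\chi\in C_c^\infty(\Omega)$ such that

$$P:=\iint\big(\eta(U)\chi_t+q(U)\chi_x\big)\ne0 .$$

Choose intervals $J_0\Subset J_1\Subset J$ with $\operatorname{supp}\chi\subset I\times J_0$. Drop the index $n$ and put $\mathcal E=\|u-U\|_{L^2(\Omega)}$, which is bounded by (2.1). Testing (5.1) with $\chi$ gives

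$$\iint\big(\gamma\chi_t+(2K-u)\gamma\chi_x-2\delta\gamma\chi_{xxx}\big)=\varepsilon\iint u_y\Gamma_y\,dy\,dt, \tag{5.4}$$

where $\Gamma(t,y)=a^{-1}\int G(x,y)^2\chi(t,x)\,dx$.

For each $(t,y)$ we apply Lemma 7 to $w(x)=u(t,y+ax)$. By scaling,

$$\gamma(t,y)=F(0),\qquad a\Gamma_y(t,y)=2\int F(x)\widetilde F(x)\chi(t,y+ax)\,dx .$$

*The region $y\in J_1$.* Take $c=U(t,y)$. The function $F_c\widetilde F_c$ is odd and decays exponentially, so its integral against $\chi(t,y+ax)$ is $O(a)$. By Lemma 7(ii),

$$|\gamma-\eta(U)|+a|\Gamma_y|\le C(D+m+a).$$

We claim that

$$\|D\|_{L^2(I\times J_1)}+\|m\|_{L^2(I\times J_1)}\le C(\mathcal E+\sqrt a). \tag{5.5}$$

To see this, split

$$w(x)-c=(u-U)(t,y+ax)+\big(U(t,y+ax)-U(t,y)\big).$$

Where $y+ax\in J$, the first summand contributes $C\mathcal E$ to (5.5), by Fubini for $D$ and by the Hardy–Littlewood maximal theorem for $m$. For small $a$, the remaining points affect only $D$, and their contribution is exponentially small in $1/a$ by (2.1). The second summand contributes $C\sqrt a$. Indeed, (2.3) implies, uniformly for $t\in I$ and $l>0$,

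$$\int_{J_1}\big(\operatorname{osc}_{[y-l,y+l]}U(t)\big)^2dy\le Cl .$$

This proves (5.5).

*The region $y\notin J_1$.* Take $c=0$, so that $m\le\mathcal Mu(t,y)$, the maximal function in space. Since $\|w\|\le Aa^{-1/2}$, Lemma 7(iii) applies with $\beta=\sqrt a$ when $a$ is small. Together with Lemma 7(i), it gives

$$a|\Gamma_y|\le C(1+\mathcal Mu(t,y))\exp\big(-\operatorname{dist}(y,J_0)/\sqrt a\big).$$

The $L^2$ norm of the right side over $I\times(\mathbb R\setminus J_1)$ is $O(a)$.

Combining the two regions,

$$\|\gamma-\eta(U)\|_{L^2(I\times J_1)}+a\|\Gamma_y\|_{L^2(I\times\mathbb R)}\le C(\mathcal E+\sqrt a).$$

The left side of (5.4) is therefore $P+O(\mathcal E+\sqrt a)$. On the right side we use $\varepsilon\|u_y\|_{L^2(I\times\mathbb R)}\le A\sqrt\varepsilon$. We obtain

$$|P|\le C\Big(1+\frac{\sqrt\varepsilon}a\Big)(\mathcal E+\sqrt a).$$

By hypothesis $a\to0$ and $\varepsilon/a\to0$, so $(1+\sqrt\varepsilon/a)\sqrt a\to0$. Hence, for large $n$,

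$$\mathcal E\ge\frac{|P|}{2C}\Big(1+\sqrt{\frac{\varepsilon}{6\delta}}\Big)^{-1}.$$

This proves Theorem 2(ii). ∎

### End of the proof of Theorem 1

Clearly (b) implies (c). It remains to show that (c) implies (a).

First, $U$ has a shock somewhere. By Vol'pert's chain rule for $BV$ functions, the production of every smooth entropy is concentrated on the jump set of $U$. For $U^2/2$ its density on that set is nonzero, the dissipation rate of a jump being $|[U]|^3/12$ (see [D]). If there were no shock, the jump set would have zero length, and so $(U^4)_t+(\frac45U^5)_x=0$. Then $\int U^4\,dx$ would be constant for $t>0$. It tends to zero as $t\to\infty$ by (2.3). This would force $U=0$, and hence $u_0=0$.

Now assume (c). The equations give $\partial_x(u_n^2-U^2)\to0$ in distributions. The sequence $u_n^2-U^2$ is bounded in $L^1((0,T)\times\mathbb R)$ for each $T$. Any weak-$*$ limit is thus a finite measure invariant under translations in $x$, and so is zero. Together with $u_n\rightharpoonup U$, this gives $u_n\to U$ in $L^2(\Omega)$ for every $\Omega\Subset(0,\infty)\times\mathbb R$.

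If (a) failed, then along a subsequence $|\delta_n|/\varepsilon_n\ge c>0$, and hence $|\delta_n|/\varepsilon_n^2\to\infty$. This contradicts Theorem 2(ii) on a set containing a shock. ∎

## 6. Proof of Theorem 3

Passing to a moving frame, we may assume $f(0)=f'(0)=0$. The entropy solution is $U=H_x$, where

$$H(t,x)=\min_y\big[h_0(y)+tf^*((x-y)/t)\big]$$

and $f^*$ is the Legendre transform of $f$. Define the primitives $h_n$ as in Section 2, with $f(u)$ in place of $u^2/2$. Estimates (2.1) and (2.2) remain valid. Thus $|h_n|\le C(1+|x|^{1/2})$, and every subsequence has a further subsequence converging locally uniformly to some $\bar h$ with $\bar h(0)=h_0$. We show that $\bar h=H$. The index $n$ is often omitted.

**Step 1: amplitude.** We claim that there are times $t_n>0$, $t_n\to0$, such that

$$|\delta_n|(1+S_n)=o(\varepsilon_n),\qquad S_n:=\|u_n\|_{L^\infty([t_n,T]\times\mathbb R)}. \tag{6.1}$$

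This is immediate under the second hypothesis of the theorem. Under the first, use (2.1) to choose $t_n\in(0,\varepsilon)$ with $\|u_x(t_n)\|\le A/\varepsilon$. With $V(u)=\int_0^uf$,

$$\frac d{dt}\int\Big(\frac{u_x^2}2-\frac{V(u)}\delta\Big)=-\varepsilon\int u_{xx}^2+\frac\varepsilon\delta\int f'(u)u_x^2 .$$

We have $|V(u)|\le C|u|^3$ and $|f'(u)|\le C|u|$. Integrating in time and using (2.1) and $\|u\|_\infty^2\le\|u\|\|u_x\|$, we get $S^4\le C(\varepsilon^{-2}+S/|\delta|)$. So $S\le C(\varepsilon^{-1/2}+|\delta|^{-1/3})$, and (6.1) follows from $\delta=o(\varepsilon^{3/2})$.

**Step 2: $\bar h\le H$.** For each $c$, the inequality $f(u)\ge cu-f^*(c)$ gives $\bar h_t+c\bar h_x\le f^*(c)$ in distributions. Integrating along straight lines gives $\bar h\le H$.

**Step 3: a weighted energy estimate.** Fix $\tau\in(0,T]$, $y\in\mathbb R$ and $N\ge2$. Solve $\zeta_t+f(\zeta_x)=0$ backward from

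$$\zeta(\tau,x)=-\sqrt{N^{-2}+N^2(x-y)^2}.$$

This datum is concave, so the backward characteristics spread. Hence $\zeta$ is smooth on $[0,\tau]\times\mathbb R$, its derivatives of positive order are bounded, and $\zeta=-N|x|+O(1)$. On the characteristic from $(0,x_0)$ to $(\tau,x)$ we have $\zeta(\tau,x)=\zeta(0,x_0)+\tau f^*((x-x_0)/\tau)$. Therefore

$$b:=\inf\big(h_0-\zeta(0)\big)\ge\inf\big(H(\tau)-\zeta(\tau)\big). \tag{6.2}$$

For fixed $\theta\in(0,1]$ put

$$z=h_n-\zeta,\qquad v=z_x,\qquad\Phi=e^{-z/\theta},\qquad\mathcal J(t)=\int\Phi\,\big(\theta+\tfrac12v^2\big)\,dx .$$

Integration by parts gives $\dot{\mathcal J}=-\int\Phi Yz_t$, where $Y=1-v^2/(2\theta)+v_x$. Moreover,

$$-z_t=\Pi+\delta v_{xx}-\varepsilon v_x+O(\varepsilon),\qquad \Pi(t,x,v)=f(\zeta_x+v)-f(\zeta_x).$$

Let $Q(t,x,v)=\int_0^v\Pi(t,x,w)\,dw$. Its partial derivative $Q_x$ at fixed $v$ is $O(v^2)$. Since $\Phi_x=-v\Phi/\theta$,

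$$\int\Phi\,\Pi v_x=\int\Phi\Big(\frac{vQ}\theta-Q_x\Big),\qquad\int\Phi f'(\zeta_x)v=\theta\int\Phi f''(\zeta_x)\zeta_{xx}.$$

Also $\Pi=f'(\zeta_x)v+O(v^2)$. The error formula for the trapezoidal rule gives $vQ-\frac12v^2\Pi\le-c_0v^4/12$, which is the coercivity familiar from Tartar's div–curl argument. Hence

$$\int\Phi Y\Pi\le C\mathcal J-\frac{c_0}{12\theta}\int\Phi v^4, \tag{6.3}$$

with $C$ independent of $n$ and $\theta$.

The dispersive term is

$$\delta\int\Phi Yv_{xx}=\int\Phi\,\frac{\delta v}\theta\Big[\Big(1-\frac{v^2}{2\theta}\Big)v_x+\frac32v_x^2\Big].$$

By (6.1), $\delta v=o(\varepsilon)$ uniformly for $t\ge t_n$. So for fixed $\theta$ and large $n$, the terms of $\dot{\mathcal J}$ not covered by (6.3) sum to at most

$$\int\Phi\Big[-\frac\varepsilon2v_x^2+C_\theta\varepsilon(1+v^2)(1+|v_x|)\Big]\le C_\theta'\,\varepsilon\int\Phi(1+v^4).$$

It follows that $\dot{\mathcal J}\le(C+1)\mathcal J$ on $[t_n,\tau]$ for all large $n$.

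**Step 4: $\bar h\ge H$.** Let $b_n=\inf z(t_n)$, so that $b_n\to b$. Since $\theta\le1$,

$$\Phi(t_n)\le e^{-b_n/\theta}e^{-(z(t_n)-b_n)}\le Ce^{-b_n/\theta}e^{-|x|}.$$

Thus $\mathcal J(t_n)\le Ce^{-b_n/\theta}$ by (2.1). Gronwall's inequality and Fatou's lemma give

$$\theta\int e^{-(\bar h-\zeta)(\tau,x)/\theta}\,dx\le Ce^{-b/\theta},$$

with $C$ independent of $\theta$. Letting $\theta\to0$ and using continuity, we get $(\bar h-\zeta)(\tau,\cdot)\ge b$. Evaluating at $y$ and using (6.2),

$$\bar h(\tau,y)+N^{-1}\ge\inf_x\big[H(\tau,x)+N|x-y|\big].$$

Letting $N\to\infty$ gives $\bar h(\tau,y)\ge H(\tau,y)$.

**Step 5: strong convergence.** We have shown that $h_n\to H$ locally uniformly. As in Section 4, it follows that $u_n\rightharpoonup U$ in $L^2$ and that $f(u_n)\to-H_t=f(U)$ in distributions. The inequality

$$\tfrac{c_0}2(u_n-U)^2\le f(u_n)-f(U)-f'(U)(u_n-U)$$

gives strong $L^2$ convergence on compact subsets of $(0,T)\times\mathbb R$. The bound (2.1) extends it up to $t=0$ and $t=T$. ∎
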